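\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{convention}{Convention}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Zariski closures of isomonodromic deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

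\begin{document}

\begin{abstract}
We find the algebraic relations satisfied by the isomonodromic deformation of
a semisimple connection on a complete curve whose genus is large compared to
the rank. The Zariski closure of the deformation is a component of the locus
of connections that reduce to its algebraic monodromy group. This classifies
the algebraic subvarieties of the de Rham moduli space invariant under the
isomonodromy foliation. For $SL_2$ we obtain the classification in every genus
$g\ge2$. For connected monodromy groups the large genus result also holds over
smaller bases, such as a general pencil of plane curves.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

When a curve moves in an algebraic family, a connection on it can be carried
along without changing its monodromy. This deformation solves a non-linear
algebraic differential equation, the non-abelian Gauss--Manin connection of
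Simpson~\cite{Simpson}. We ask which algebraic relations a \emph{given}
solution satisfies. Equivalently, we ask which algebraic subvarieties of the
moduli space of connections are unions of isomonodromic deformations. Such
subvarieties are non-abelian analogues of flat subbundles in cohomology,
see~\cite{Litt,Lam}.

Two extreme cases have been studied. Algebraic solutions correspond to finite
orbits of the mapping class group~\cite{CousinHeu}. They have finite monodromy
if the group is $SL_2$ and the genus is at least two~\cite{BGMW}, or if the
genus is at least the square of the rank~\cite{LL}. At the other end,
Katzarkov, Pantev and Simpson~\cite{KPS} proved that some solution is Zariski
dense, for Lefschetz pencils of high degree and connections of odd rank; see
also~\cite{Banerjee}. For a given transcendental solution there are theorems
saying that it leaves particular subvarieties, such as the locus of unstable
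bundles~\cite{BHH,LL2}.

Closures of mapping class group orbits in character varieties are studied
in~\cite{PreviteXia} and~\cite{GolsefidyTamam} in rank two, and
in~\cite{CantatLoray} with applications to the sixth Painlev\'e equation. Such
results do not answer our question by themselves, because the
Riemann--Hilbert map is transcendental. An algebraic subvariety of the space
of connections gives only an analytic subset of the character variety.

We answer the question for all semisimple connections of any rank when the
genus is large enough (Theorem~\ref{main}), and for $SL_2$ in every genus
$g\ge2$ (Theorem~\ref{ranktwo}). We also treat families over small bases,
where the equation may be an ordinary one (Theorem~\ref{families}). The two
algebraic structures are linked by Theorem~\ref{twist}: the monodromy
representations of an invariant algebraic subvariety are stable under the
continuous groups generated by Dehn twists.

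We state the results in \S\ref{sresults} and prove Theorem~\ref{twist} in
\S\ref{stwist}. In \S\ref{skill} and \S\ref{sorbits} we prove the facts about
mapping class group orbits that are needed to apply it. Theorems~\ref{main}
and~\ref{families} are proved in \S\ref{sproofs}, and the last section treats
the group $SL_2$.

\section{Main results}\label{sresults}

\begin{convention}
We work over $\C$. Reductive groups may be disconnected. A \emph{very general}
point of an irreducible algebraic (analytic) set is a point outside a
countable union of proper closed algebraic (analytic) subsets. A \emph{simple
curve} is an isotopy class of non-separating simple closed curves.
\end{convention}

\subsection{Connections on a family of curves}

\subsubsection{Moduli spaces}
Let $X\to S$ be a smooth projective family of connected curves of genus
$g\ge2$ over a smooth connected variety. Fix $s_0\in S$, and set
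$\Sigma=X_{s_0}$, $\pi=\pi_1(\Sigma)$. Let $\Gamma$ be the image of
$\pi_1(S,s_0)$ in the mapping class group $\Mod(\Sigma)$. The latter is the
quotient of the group $\Aut^+(\pi)$ of orientation preserving automorphisms by
the inner ones. We call the family \emph{versal} if the map from $S$ to the
moduli stack of curves is finite \'etale. The universal curve with level three
structure is an example.

Let $M\to S$ be the coarse moduli space of rank $r$ bundles with connections
on the fibers of $X$, see~\cite{Simpson}. Its points correspond to semisimple
connections. Analytically, $M$ is the flat bundle over $S$ whose fiber is the
character variety
\[
M_B=\Hom(\pi,GL_r)/\!/GL_r
\]
and whose monodromy is the action of $\Gamma$. We denote the class of $\rho$
in $M_B$ by $[\rho]$.

\subsubsection{Leaves}
The \emph{leaf} of $\rho$ is the set of points of $M$ obtained by transporting
$[\rho]$ along paths in $S$. A subset $Z\subset M$ is \emph{invariant} if it
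is a union of leaves. In this case we set
\[
Z_B=\{\rho\in\Hom(\pi,GL_r):[\rho]\in Z_{s_0}\}.
\]
If $Z$ is Zariski closed, then $Z_B$ is a closed analytic subset.

\subsubsection{Reductions of the structure group}
Let $H\subset GL_r$ be a reductive subgroup and $W$ an irreducible component
of $\Hom(\pi,H)$. Denote by $[W]$ the closure of its image in $M_B$. Denote by
$M_W$ the closure, in the usual topology, of the union of the leaves of all
$\rho\in W$.

\begin{proposition}\label{basic}
{\rm(a)} The Zariski closure of a leaf is invariant.\\
{\rm(b)} $M_W$ is an irreducible invariant algebraic subvariety of $M$. Its
fiber over $s_0$ is the union of the finitely many $\Gamma$-translates of
$[W]$.
\end{proposition}

We shall deduce this from~\cite{Simpson} in \S\ref{sbasic}.

\subsection{Closures of leaves}

\begin{theorem}\label{main}
For every $r$ there is a number $g(r)$ with the following property. Let
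$X\to S$ be a versal family of genus $g\ge g(r)$. Let $\rho:\pi\to GL_r$ be a
semisimple representation and $H$ the Zariski closure of its image. Then
$\rho$ lies on a unique irreducible component $W$ of $\Hom(\pi,H)$, and the
Zariski closure of the leaf of $\rho$ is $M_W$. Its relative dimension over
$S$ is
\begin{equation}\label{dimension}
(2g-2)\dim H+2\dim Z(H),
\end{equation}
where $Z(H)$ is the center of $H$.
\end{theorem}

Thus~(\ref{dimension}) is the transcendence degree over $\C(S)$ of the
corresponding solution of the isomonodromy equation.

\begin{corollary}
Let the family be versal, of genus $g\ge g(r)$.\\
{\rm(a)} The irreducible closed invariant subvarieties of $M$ are exactly the
varieties $M_W$.\\
{\rm(b)} An invariant subset $Z\subset M$ is Zariski closed if and only if
$Z_{s_0}$ is Zariski closed in $M_B$.
\end{corollary}

\begin{remark}
Some condition on the genus is necessary. In every genus $g\ge2$ there are
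representations with infinite image and finite orbit~\cite{KS}, and these give
algebraic leaves~\cite{CousinHeu}. Our value of $g(r)$, given
by~(\ref{genus}), is explicit but very large. We do not know the optimal one.
\end{remark}

\begin{theorem}\label{ranktwo}
Let $X\to S$ be a versal family of any genus $g\ge2$, and let
$\rho:\pi\to SL_2$ be semisimple. Let $H$ be the Zariski closure of its image
and $W$ the component of $\Hom(\pi,H)$ containing $\rho$. Then the Zariski
closure of the leaf of $\rho$ is $M_W$. Every irreducible closed invariant
subvariety of the moduli space of $SL_2$-connections has this form.
\end{theorem}

For instance, the leaf of a Fuchsian representation is Zariski dense, although
it is a closed analytic subset.

\subsection{Other families}

Let $\cX\to T$ be a flat projective family over a smooth algebraic curve.
Suppose that its fiber over $0\in T$ is irreducible, with one node as its only
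singularity, and that its restriction to $T\setminus0$ is a pullback of
$X\to S$. On a nearby fiber take the curve that shrinks to the node, and
transport it to $\Sigma$ along any path in $S$. The simple curves obtained in
this way are the \emph{vanishing cycles} of $X\to S$. They form a
$\Gamma$-invariant set.

\begin{theorem}\label{families}
Let $X\to S$ be a family of genus $g\ge g(r)$ that has a vanishing cycle, and
suppose that $\Gamma$ has finite index in $\Mod(\Sigma)$. Then the conclusion
of Theorem~\ref{main} holds whenever $H$ is connected.
\end{theorem}

\begin{remark}
A general pencil of plane curves of large degree satisfies these conditions,
the finiteness of the index being a theorem of Salter~\cite{Salter}. Here the
leaves are analytic curves. Each of them whose monodromy is Zariski dense in
$SL_r$ is Zariski dense in the whole space of $SL_r$-connections.
\end{remark}

\subsection{Twists}\label{sstwists}

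Let $\gamma$ be a simple curve. Choose generators $a_1,b_1,\ldots,a_g,b_g$ of
$\pi$ with the relation $\prod[a_i,b_i]=1$, where $[a,b]=aba^{-1}b^{-1}$, so
that $b_1$ represents $\gamma$. We write $\rho(\gamma)$ for $\rho(b_1)$.
Suppose that $h$ commutes with $\rho(\gamma)$. The \emph{twist} of $\rho$ along
$\gamma$ by $h$ is obtained by replacing $\rho(a_1)$ with $\rho(a_1)h$ and
keeping the other generators. In other words, we cut the local system along
$\gamma$ and glue it back by $h$. For $h=\rho(\gamma)$ this is the action of a
Dehn twist.

Let $A_\gamma(\rho)$ be the identity component of the Zariski closure of the
group generated by $\rho(\gamma)$. A conjugation invariant set of
representations is \emph{$\gamma$-stable} if together with $\rho$ it contains
its twists along $\gamma$ by all $h\in A_\gamma(\rho)$.

\begin{theorem}\label{twist}
Let $X\to S$ be any family and $Z\subset M$ a Zariski closed invariant subset.
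Then $Z_B$ is $\gamma$-stable for every vanishing cycle $\gamma$.
\end{theorem}

There is no condition on the genus or the rank here.

\section{Proof of Theorem~\ref{twist}}\label{stwist}

Near a nodal curve an isomonodromic deformation expands in complex powers of
the smoothing parameter; for Painlev\'e equations this goes back to
Jimbo~\cite{Jimbo}. We shall treat these powers as independent variables. To
extend the resulting family over the nodal curve we use the matrix equations
that describe torsion-free sheaves at a node, as in~\cite{Faltings}.

\subsection{A lemma on linear flows}

\begin{lemma}\label{linear}
Let $L$ be an operator on a finite-dimensional space $V$, all of whose
eigenvalues have positive real parts. Let $p\in V$, and let $F$ be a
holomorphic function near $0\in V$ such that $F(e^{sL}p)=0$ for all real
$s\ll0$. Then near the origin $F$ vanishes on the Zariski closure of
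$\{e^{sL}p:s\in\C\}$.
\end{lemma}

\begin{proof}
Choose coordinates adapted to the generalized eigenspaces of $L$, and give
each coordinate its eigenvalue as a weight. Let $F_\nu$ be the part of weight
$\nu$ of the Taylor series of $F$. Only finitely many monomials have weight
with real part below a given bound, so $F_\nu$ is a polynomial. We have
$F_\nu(e^{sL}p)=e^{\nu s}P_\nu(s)$, where $P_\nu$ is a polynomial.

Suppose that some $P_\nu$ is non-zero, and let $\lambda$ be the least real
part of such a $\nu$. The monomials whose weights have real part greater than
$\lambda$ are multiples of finitely many of them. Hence their total
contribution to $F(e^{sL}p)$ is $O(e^{(\lambda+\delta)s})$ as $s\to-\infty$,
for some $\delta>0$. It follows that
\[
\sum_{\mathop{\mathrm{Re}}\nu=\lambda}e^{(\nu-\lambda)s}P_\nu(s)\to0,
\qquad s\to-\infty.
\]
This is impossible for a non-zero exponential polynomial with purely imaginary
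exponents. Thus every $F_\nu$ vanishes on the orbit, and hence on its Zariski
closure. It remains to note that $F=\sum F_\nu$ on a polydisk.
\end{proof}

\subsection{A normalization}
Fix $\rho\in Z_B$. Since $\gamma$ is non-separating, there is a character
$\chi$ of $\pi$ of finite order such that $\chi(\gamma)\rho(\gamma)$ has no
positive real eigenvalue. Pass to a finite \'etale cover of $S$ whose monodromy
fixes $\chi$. Then $\gamma$ is still a vanishing cycle, and tensoring with
$\chi$ is an algebraic automorphism of $M$ that takes leaves to leaves. It
commutes with twists and does not change $A_\gamma(\rho)$. So we may assume
that $\rho(\gamma)$ has no positive real eigenvalue.

Let $\cX\to T$ be a degeneration with vanishing cycle $\gamma$. Let
$\Delta=\{|t|<\epsilon\}$ be a small disk around $0\in T$. Since $Z$ is
invariant, we may identify $\Sigma$ with the fiber over some
$t_0\in\Delta\setminus0$. The node has a neighbourhood
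\[
N=\{(u,v,t):uv=t^m,\ |u|<1,\ |v|<1,\ t\in\Delta\},\qquad m\ge1.
\]
Let $\cX'$ be the complement of $\{|u|\le\frac12,|v|\le\frac12\}$ in
$\cX|_\Delta$. It is a topologically trivial bundle over $\Delta$ with fiber
$\Sigma\setminus\gamma$. It meets $N$ in two disjoint sets
$N_u=\{|u|>\frac12\}$ and $N_v=\{|v|>\frac12\}$.

The representation $\rho$ gives a flat bundle $\cE'$ on $\cX'$. Write its
monodromy around $N_u$ as $e^{2\pi iR}$, where the eigenvalues $\alpha$ of $R$
satisfy
\begin{equation}\label{strip}
0<\mathop{\mathrm{Re}}\alpha<1.
\end{equation}
We trivialize $\cE'$ over $N_u$ and $N_v$ so that the connection becomes
\[
d-R\frac{du}u\qquad\mbox{and}\qquad d-(1-R)\frac{dv}v
\]
respectively. Denote the coordinate columns of a section by $y_u$ and $y_v$.

\subsection{Gluing}
Set $V=\C\times\Mat_r\times\Mat_r$ and consider the analytic set
\[
B=\{(t,C,C')\in V:\ t\in\Delta,\ CC'=C'C=t^m,\ CR=RC,\ C'R=RC'\}.
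\]
On $N\times_\Delta B$ consider the coherent sheaf of pairs $(y_u,y_v)$ such
that
\begin{equation}\label{glue}
Cy_v=vy_u,\qquad uy_v=C'y_u.
\end{equation}
It is free with coordinates $y_u$ where $u\ne0$, and free with coordinates
$y_v$ where $v\ne0$. Hence it glues with $\cE'$ into a coherent analytic sheaf
$\cE$ on $\cX\times_TB$.

The vector field $\theta=u\partial_u-v\partial_v$ generates the dual of the
relative dualizing sheaf $\omega$ on $N$. The formula
\[
\nabla_\theta(y_u,y_v)=(\theta y_u-Ry_u,\ \theta y_v+(1-R)y_v)
\]
preserves~(\ref{glue}) and agrees with the connection on $\cE'$. We get a
relative connection $\nabla:\cE\to\cE\otimes\omega$.

Let $B^*\subset B$ be given by $t\ne0$. There $C'=t^mC^{-1}$, and each point
gives a bundle with connection on a smooth curve. By~(\ref{glue}), the
horizontal section $y_u=u^Rk$ continues across the annulus as
\begin{equation}\label{continue}
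y_v=v^{1-R}\,C^{-1}t^{mR}k.
\end{equation}
Fix a branch of $\log t_0$. Changing the trivialization over $N_v$ by a
constant matrix commuting with $R$, we may assume that $(t,C)=(t_0,t_0^{mR})$
gives $\rho$. Then~(\ref{continue}) shows two things.
\begin{itemize}
\item[(i)] The points $(t,C)=(e^s,e^{smR})$ give connections on the leaf of
$\rho$.
\item[(ii)] The points $(t_0,t_0^{mR}h)$, where $h\in A_\gamma(\rho)$, give
the twists of $\rho$ by all the elements of $A_\gamma(\rho)$.
\end{itemize}

\subsection{Equations at the nodal curve}
Let $Y\subset B^*$ be the set of points whose connections lie in $Z$. It is a
closed analytic subset. The next lemma is the only place where we use that $Z$
is algebraic.

\begin{lemma}\label{equations}
Near $0\in V$ the subset $Y\subset B^*$ is cut out by finitely many functions
holomorphic in a full neighbourhood of $0$.
\end{lemma}

\begin{proof}
We use relative GAGA~\cite{GrauertRemmert,Hakim}. It says that on a projective
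family over the germ $(B,0)$, coherent analytic sheaves and their morphisms
come from algebraic ones over the local ring $\cO_{B,0}$. This applies to
$\nabla$ too, since $\nabla$ is a linear splitting of the extension of $\cE$
by $\cE\otimes\omega$ induced by the sheaf of relative 1-jets.

All the data are defined over a finitely generated subalgebra of $\cO_{B,0}$.
So, after shrinking $B$ and $T$, we get an affine $T$-scheme $B_1$ of finite
type and a holomorphic map $\iota:B\to B_1$ over $T$, such that $(\cE,\nabla)$
is the pullback of an algebraic sheaf with connection on $\cX\times_TB_1$.

Let $Q\subset B_1$ be the reduced locally closed subscheme of points over
$T\setminus0$ at which the restriction of this sheaf to the fiber has rank
$r$. A coherent sheaf with connection on a smooth curve is locally free. Hence
over $Q$ we have a family of bundles with connections and a morphism
$Q\to M$. Let $Q_Z$ be the preimage of $Z$. Since $\iota(B^*)\subset Q$, the
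pullbacks of equations of the closure of $Q_Z$ in $B_1$ are the required
functions.
\end{proof}

\subsection{End of the proof}
Let $G\subset\C^\times\times GL_r$ be the Zariski closure of the one-parameter
group $(e^s,e^{smR})$. It is a connected algebraic group, which we embed into
$V$ by $(t,C)\mapsto(t,C,t^mC^{-1})$. Its part $G_\epsilon$ where
$|t|<\epsilon$ lies in $B^*$. This part is connected, because $t:G\to\C^\times$
is a fiber bundle and $\Delta\setminus0\hookrightarrow\C^\times$ is a homotopy
equivalence.

The one-parameter group is the orbit $e^{sL}(1,1,1)$ of the operator
\[
L(t,C,C')=(t,\ mRC,\ m(1-R)C').
\]
By~(\ref{strip}) its eigenvalues have positive real parts. By (i) this orbit
lies in $Y$ for $s\ll0$. Lemmas~\ref{equations} and~\ref{linear} show that $Y$
contains a non-empty open subset of $G_\epsilon$. Therefore
$Y\supset G_\epsilon$.

Finally, $G$ contains $(1,e^{2\pi imR})$, and so it contains
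$\{1\}\times A_\gamma(\rho)$. Theorem~\ref{twist} now follows from (ii).

\section{Killing a simple curve}\label{skill}

In this section we show that in large genus the orbit closure of any
representation contains a representation that is trivial on a simple curve.

\subsection{Moves}\label{ssmoves}
Let $F_h$ be the free group on $a_1,b_1,\ldots,a_h,b_h$. We call $(a_i,b_i)$
its $i$-th \emph{handle}. A \emph{block} of genus $k$ is a run of $k$
consecutive handles. Let $\cA_h$ be the group of automorphisms of $F_h$ fixing
$\prod[a_i,b_i]$. It is the mapping class group of a surface of genus $h$ with
one boundary circle. In particular, it maps onto the mapping class group of
the once punctured surface and onto $Sp_{2h}(\Z)$, see~\cite{FarbMargalit}.

A pair in the $\cA_h$-orbit of $(a_1,b_1)$ is called \emph{standard}. Its
first entry is called \emph{simple}. A direct check shows that the following
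substitutions belong to $\cA_h$; the generators not shown are fixed.
\begin{align}
(a_1,b_1)&\mapsto(a_1b_1^{\pm1},b_1),\qquad
(a_1,b_1)\mapsto(a_1,b_1a_1^{\pm1});\label{move1}\\
(a_1,b_1,a_2,b_2)&\mapsto(a_2,\,b_2,\,c^{-1}a_1c,\,c^{-1}b_1c),
\qquad c=[a_2,b_2];\label{move2}\\
(a_1,b_1,a_2,b_2)&\mapsto(a_1a_2,\,a_2^{-1}b_1a_2,\,z^{-1}a_2z,\,b_2z),
\qquad z=b_1^{-1}a_2.\label{move3}
\end{align}
They can be applied to any handle or pair of adjacent handles.

By~(\ref{move1}), if $(x,y)$ is standard, then so are $(xy,x^{-1})$,
$(y^{-1},yx)$ and $(y^{-1},yxy^{-1})$. By~(\ref{move2}), any chosen handles can
be brought to the front unchanged. In particular, all $a_i$ and $b_i^{-1}$ are
simple. Now split the handles into a left and a right block, and
combine~(\ref{move3}) with automorphisms of the blocks. We get:
\begin{equation}\label{product}
\parbox{0.8\textwidth}{if $(x,y)$ is standard in the left block and $s$ is
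simple in the right block, then $(xs,s^{-1}ys)$ is standard; in particular,
$xs$ is simple.}
\end{equation}

A \emph{translate} of a homomorphism $\sigma$ from $F_h$ is its composition
with an element of $\cA_h$.

\subsection{Finite quotients}
By Jordan's theorem there is $J=J(r)$ such that every finite subgroup of
$GL_r$ has a normal abelian subgroup of index at most $J$. Set $q=J^2(r+1)$.
The pigeonhole argument below is that of Dunfield and
Thurston~\cite[\S6]{DunfieldThurston}.

\begin{lemma}\label{finite}
Let $K\subset GL_r$ be an algebraic subgroup. Every homomorphism
$\sigma:F_{nq}\to K$ has a translate that maps the first $n$ handles into the
identity component $K^\circ$.
\end{lemma}

\begin{proof}
Say that $k$ \emph{suffices} for a group $Q$ if every homomorphism $F_k\to Q$
has a translate killing the first handle. In genus $nk$ we can then kill one
handle in each of $n$ blocks and bring these handles to the front. So we have
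to show that $q$ suffices for $K/K^\circ$. We also see that if $k_1$ suffices
for a quotient and $k_2$ for the kernel, then $k_1k_2$ suffices for the group.

Some finite subgroup of $K$ maps onto $K/K^\circ$
\cite[Lemme~5.11]{BorelSerre}. Hence $K/K^\circ$ has a normal abelian subgroup
with at most $r$ generators and of index at most $J$.

The number $r+1$ suffices for an abelian group with $r$ generators. Indeed,
lift the homomorphism to $\Z^r$, getting $r$ linear forms on $\Z^{2r+2}$. An
integral symplectic transformation makes the first form supported on the last
handle. A transformation of the remaining handles makes the second form
supported on the last two, and so on. The first handle is then killed.

It remains to show that $J^2$ suffices for a group of order at most $J$. In a
block of genus $J$, two of the elements $1,a_1,a_1a_2,\ldots,a_1\cdots a_J$
have the same image. So some product $a_i\cdots a_j$ is killed, and it is
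simple by~(\ref{product}). Hence this block has a standard pair whose second
entry is killed. In genus $J^2$ we can therefore arrange that
$b_1,\ldots,b_J$ are killed. Again some product $a_i\cdots a_j$ with $j\le J$
is killed. Set $s=a_{i+1}\cdots a_j$. Then $(a_is,s^{-1}b_is)$ is a standard
pair, and both of its entries are killed.
\end{proof}

\subsection{Growth}
For $\sigma:F_h\to GL_r$ let $O(\sigma)$ be the Zariski closure of its
$\cA_h$-orbit in $\Hom(F_h,GL_r)$. Set
\[
D(\sigma)=\{\tau(a_1):\tau\in O(\sigma)\}.
\]
This is a constructible subset of the Zariski closure of the image of
$\sigma$. It contains $\tau(s)$ for all $\tau\in O(\sigma)$ and all simple $s$.

Split the handles into blocks, and let $\sigma_1,\ldots,\sigma_n$ be the
restrictions of $\sigma$. Then $O(\sigma)\supset\prod O(\sigma_i)$,
so~(\ref{product}) gives
\begin{equation}\label{Dproduct}
D(\sigma)\supset D(\sigma_{i_1})\cdots D(\sigma_{i_k}),
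\qquad i_1<\ldots<i_k,\quad k\ge1.
\end{equation}

We shall use the theorem of Landesman and Litt~\cite[Theorem~1.2.1]{LL}.
\emph{Consider a representation of the fundamental group of a punctured
surface of genus $h$, of dimension less than $\sqrt{h+1}$. If its conjugacy
class has a finite orbit under the mapping class group, then its image is
finite.} Set $h_0=\max(r^4,4)$.

\begin{lemma}\label{growth}
Let $K\subset GL_r$ be a connected group of dimension $d\ge1$. Suppose that
there are at least $2d(d+1)$ blocks, that each has genus at least $h_0$, and
that each $\sigma_i$ has Zariski dense image in $K$. Then $D(\sigma)=K$.
\end{lemma}

\begin{proof}
Set $D_i=D(\sigma_i)\cup\{1\}$. Let $P_j$ be the closure of $D_1\cdots D_j$,
with $P_0=\{1\}$. We claim that $\dim P_{j+d+1}>\dim P_j$ unless $P_j=K$.

Suppose that $P_j\ne K$ and that the dimensions are equal. Let $E$ be a
component of $P_j$ of maximal dimension. Let $N_0\ne K$ be the identity
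component of $\{x\in K:Ex=E\}$. Define a decreasing sequence of connected
groups by
\[
N_k=\Bigl(\bigcap_{x\in D_{j+k}}x^{-1}N_{k-1}x\Bigr)^\circ.
\]
For some $k\le d$ we have $N_k=N_{k-1}$. Then $D_{j+k}$ normalizes $N_k$.
Since $D_{j+k}$ generates a dense subgroup, $N_k$ is normal in $K$.

Let $C$ be an irreducible component of the closure of $D_{j+k+1}$, and let
$y\in D_{j+1}\cdots D_{j+k}$. The closure of $EyC$ is an irreducible subset of
$P_{j+d+1}$, so it has the same dimension as $E$. It therefore equals $Eyx$ for
every $x\in C$. Thus $yCC^{-1}y^{-1}$ stabilizes $E$. This set is irreducible
and contains $1$, so it lies in $N_0$. Removing the factors of $y$ one at a
time from the left, we get $CC^{-1}\subset N_k$.

Hence $D_{j+k+1}$ has finite image in $K/N_k$. Since $a_i$ and $b_i^{-1}$ are
simple, $\sigma_{j+k+1}$ has only finitely many translates modulo $N_k$. But
$K/N_k$ is a non-trivial connected group. It has a representation of dimension
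at most $\max(r^2,2)$ with infinite image: take the adjoint representation if
the group is not commutative, and a surjection onto $\mathbb G_m$ or
$\mathbb G_a$ otherwise. The composition of this representation with
$\sigma_{j+k+1}$ contradicts the theorem of Landesman and Litt. This proves the
claim.

So the product of the $D_i$ over any $d(d+1)$ consecutive blocks contains a
dense open subset of $K\setminus\{1\}$. The product of two dense open subsets
of $K$ is $K$, and the lemma follows from~(\ref{Dproduct}).
\end{proof}

\subsection{The bound on the genus}
Set
\begin{equation}\label{genus}
n=2r^2(r^2+1)+1,\qquad h_k=(nq)^kh_0,\qquad g(r)=h_{r^2+1}.
\end{equation}

\begin{proposition}\label{kill}
Let $g\ge g(r)$, and let $\sigma:F_g\to GL_r$ have image with Zariski closure
$H$. There is $\tau\in O(\sigma)$ such that $\tau(b_1)=1$ and the images of
the handles $2,\ldots,g$ generate a Zariski dense subgroup of $H$.
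\end{proposition}

\begin{proof}
Let $k\ge0$ be the least number such that, for some translate of $\sigma$, the
image of some block of genus $h_{k+1}$ has Zariski closure $K$ of dimension at
most $k$. Such a number exists and is at most $r^2$. By Lemma~\ref{finite} we
may assume that $n$ consecutive blocks of genus $h_k$ are mapped into
$K^\circ$.

If $k=0$, we have a trivial handle. If $k>0$, each of these $n$ blocks has
dense image in $K^\circ$, by the minimality of $k$. Apply Lemma~\ref{growth}
to the first $n-1$ of them, keeping all the other handles fixed. We get a
point of $O(\sigma)$ that kills a generator $a_i$ in one of these $n-1$
blocks. By~(\ref{move1}) we can make it kill $b_i$ instead.

The handles that were kept fixed still generate a dense subgroup of $H$,
because they include the $n$-th block, which is dense in $K^\circ$. Finally,
bring the $i$-th handle to the front. Its commutator has trivial image,
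so~(\ref{move2}) does not change the images of the other handles.
\end{proof}

\section{Twist directions and orbit closures}\label{sorbits}

In this section $H\subset GL_r$ is a reductive subgroup with Lie algebra
$\fh$. The trace form $\langle\cdot,\cdot\rangle$ is non-degenerate on $\fh$.
The idea of replacing Dehn twists by the flows that contain them comes from
the work of Goldman and Xia~\cite{Goldman86,GoldmanXia}.

\subsection{Mobile representations}
The Zariski tangent space to $\Hom(\pi,H)$ at $\rho$ is the space of cocycles
$Z^1(\pi,\fh)$. We have
\begin{equation}\label{Z1}
\dim Z^1(\pi,\fh)=(2g-1)\dim H+\dim\fh^{\rho(\pi)}.
\end{equation}
The cup product is a perfect pairing on $H^1(\pi,\fh)$, see~\cite{Goldman84}.
For $U\in\fh^{\rho(\gamma)}$, the derivative at $s=0$ of the twist along
$\gamma$ by $e^{sU}$ is a \emph{twist cocycle}. Its class is Poincar\'e dual
to $\gamma\otimes U$. That is, its product with a cocycle $\xi$ equals
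\begin{equation}\label{duality}
\pm\langle\xi(\gamma),U\rangle,
\end{equation}
see~\cite{Goldman86}.

Call an element of $H^\circ$ \emph{generic} if it generates a Zariski dense
subgroup of a maximal torus. Generic elements are regular semisimple. The
non-generic ones form a countable union of proper closed subsets of $H^\circ$.

\begin{definition}
Let $\cV$ be a set of simple curves. A representation $\rho:\pi\to H$ is
\emph{$\cV$-mobile} if $H^1(\pi,\fh)$ is spanned by the twist cocycles along
those $\gamma\in\cV$ for which $\rho(\gamma)$ is generic.
\end{definition}

\begin{lemma}\label{mobile}
Let $\rho$ be $\cV$-mobile.\\
{\rm(a)} A very general point of any irreducible algebraic or analytic subset
of $\Hom(\pi,H)$ through $\rho$ is $\cV$-mobile.\\
{\rm(b)} Let $Y\ni\rho$ be a closed analytic subset of $\Hom(\pi,H)$ that is
conjugation invariant and $\gamma$-stable for all $\gamma\in\cV$. Then $\rho$
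is a smooth point of $\Hom(\pi,H)$, and $Y$ contains the irreducible component
through $\rho$.
\end{lemma}

\begin{proof}
Choose finitely many $\gamma_i\in\cV$ with generic images whose twist
cocycles, together with the coboundaries, span $Z^1(\pi,\fh)$ at $\rho$. Let
$e$ be the dimension of this space. On a Zariski neighbourhood of $\rho$ the
images of the $\gamma_i$ are regular semisimple, so their centralizers in
$\fh$ form vector bundles. By semicontinuity, on a smaller neighbourhood the
span has dimension at least $e$, while $Z^1(\pi,\fh)$ has dimension at most
$e$. Removing the countably many closed subsets where the image of some
$\gamma_i$ is not generic, we get (a).

For (b), take an irreducible component $Y_1$ of $Y$ through $\rho$. A very
general point $\rho_1\in Y_1$ is a smooth point of $Y$, lies in the above
neighbourhood, and has generic $\rho_1(\gamma_i)$. Then $A_{\gamma_i}(\rho_1)$
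is a maximal torus, so all the twist cocycles along $\gamma_i$ are tangent to
$Y_1$. So are the coboundaries. Hence $\dim Y_1\ge e$. But $e$ is the dimension
of the tangent space to $\Hom(\pi,H)$ at $\rho$, and (b) follows.
\end{proof}

\subsection{Existence of mobile representations}
Let $\rho:\pi\to H$ have Zariski dense image. Denote by $\cW$ the Zariski
closure of its orbit under $\Aut^+(\pi)\times H$ in $\Hom(\pi,H)$.

\begin{proposition}\label{exist}
Let $g\ge g(r)$. Let $\cV$ be a non-empty set of simple curves, invariant
under a subgroup of finite index in $\Mod(\Sigma)$. Then $\cW$ contains a
$\cV$-mobile representation with Zariski dense image in $H$.
\end{proposition}

\begin{proof}
Choose the generators so that $a_1$ represents a curve of $\cV$.
Proposition~\ref{kill} gives $\tau\in\cW$ with $\tau(b_1)=1$. The quotient of
$\pi$ by the normal closure of $b_1$ is $\langle a_1\rangle*\pi'$, where $\pi'$
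is the surface group on the handles $2,\ldots,g$. The group $\tau(\pi')$ is
dense in $H$. We write $\equiv$ for equality in this quotient.

\emph{Sliding the first handle.} Let $P$ be the group of those
$p\in\Aut^+(\pi)$ for which there are $w\in\pi'$ and $k\in\pi$ with
\[
p(a_1)\equiv a_1w,\qquad p(b_1)=k^{-1}b_1k,\qquad k\equiv w,
\]
and with $p(a_i)\equiv a_i$, $p(b_i)\equiv b_i$ for $i\ge2$. The map
$p\mapsto w$ is a homomorphism. Composing~(\ref{move3}) with
$b_2\mapsto b_2a_2^{-1}$, we get an element of $P$ with $w=a_2$. Conjugating it
by automorphisms of the handles $2,\ldots,g$, we get every simple $w$. Thus
$P\to\pi'$ is onto.

The translate $\tau\circ p$ differs from $\tau$ only in that $\tau(a_1)$ is
multiplied by $\tau(w)$. Since $\cW$ is closed, we may replace $\tau(a_1)$ by
any $x\in H$. Choose $x\in H^\circ$ so that $x\tau(w)$ is generic for every
$w\in\pi'$ with $\tau(w)\in H^\circ$. We shall show that $\tau$ is then
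$\cV$-mobile.

Let $P_1\subset P$ consist of the elements that preserve $\cV$ and have
$\tau(w)\in H^\circ$. It has finite index, and so does its image
$\pi''\subset\pi'$. Hence $\tau(\pi'')$ is dense in $H^\circ$. For some
$l\ge1$ the substitution $a_1\mapsto a_1b_1^l$ belongs to $P_1$. For $p\in P_1$
both $p(a_1)$ and $p(a_1b_1^l)$ represent curves of $\cV$, and both have the
generic image $x\tau(w)$.

Let $\xi$ be a cocycle whose values on these two elements are orthogonal to
$\fh^{x\tau(w)}$ for all $p\in P_1$. By~(\ref{duality}) it is enough to prove
that $\xi$ is a coboundary. We shall use three times that the centralizers in
$\fh$ of a Zariski dense set of regular semisimple elements of $H^\circ$ span
$\fh$. Indeed, a linear form vanishing on them vanishes on every Cartan
subalgebra.

\emph{The value on $b_1$.} Since $\tau(b_1)=1$, we have
\[
\xi(p(a_1b_1^l))-\xi(p(a_1))=l\,\Ad_{x\tau(w)}\Ad_{\tau(w)}^{-1}\xi(b_1).
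\]
So $\xi(b_1)$ is orthogonal to $\fh^{\tau(w)x}$ for all $w\in\pi''$. Hence
$\xi(b_1)=0$, and $\xi$ descends to $\langle a_1\rangle*\pi'$. Our condition
now reads
\begin{equation}\label{orth}
\xi(a_1)+\Ad_x\xi(w)\perp\fh^{x\tau(w)},\qquad w\in\pi''.
\end{equation}

\emph{The values on $\pi'$.} Let $\tilde H\subset\fh\rtimes H^\circ$ be the
Zariski closure of the group of pairs $(\xi(w),\tau(w))$, $w\in\pi''$. It maps
onto $H^\circ$, and the kernel is a linear subspace $\mathfrak n\subset\fh$. By
continuity, $\xi(a_1)+\Ad_x\eta$ is orthogonal to $\fh^{xy}$ for all
$(\eta,y)\in\tilde H$ such that $xy$ is regular semisimple. Thus
$\Ad_x\mathfrak n$ is orthogonal to all Cartan subalgebras, so
$\mathfrak n=0$.

Therefore $\tilde H$ is the graph of an algebraic cocycle of the reductive
group $H^\circ$, and such a cocycle is a coboundary. So $\xi$ is a coboundary
on $\pi''$. Since $\pi''$ has finite index, $\xi$ is a coboundary on $\pi'$.

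\emph{The value on $a_1$.} Coboundaries satisfy~(\ref{orth}) and vanish on
$b_1$. Subtracting one, we may assume that $\xi$ vanishes on $\pi'$.
Then~(\ref{orth}) gives $\xi(a_1)=0$. Thus $\xi=0$.
\end{proof}

\subsection{The components of the orbit closure}

\begin{proposition}\label{orbit}
Let $g\ge g(r)$, and let $\rho:\pi\to H$ have Zariski dense image.\\
{\rm(a)} The point $\rho$ is a smooth point of $\Hom(\pi,H)$, and the
component $W$ through it is a component of $\cW$.\\
{\rm(b)} If $\Gamma$ has finite index in $\Mod(\Sigma)$, then the Zariski
closure of $\Gamma\cdot[\rho]$ in $M_B$ is the union of the $\Gamma$-translates
of $[W]$.\\
{\rm(c)} If $H$ is connected, then $\cW=W$.
\end{proposition}

\begin{proof}
(a) The set $\cW$ is Zariski closed and invariant under Dehn twists, so it is
$\gamma$-stable for every $\gamma$. By Proposition~\ref{exist} and
Lemma~\ref{mobile}, one of its components is a component of $\Hom(\pi,H)$ of
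dimension $(2g-1)\dim H+\dim\fh^H$. The group $\Aut^+(\pi)\times H$ permutes
the components of an orbit closure transitively, so the same holds for a
component through $\rho$. By~(\ref{Z1}), $\rho$ is a smooth point.

(b) Consider the orbit of $\rho$ under the preimage of $\Gamma$ in
$\Aut^+(\pi)$ and under $H$. Finitely many translates of its closure cover
$\cW$. So the components of this closure have dimension $\dim W$, and the one
through $\rho$ is $W$. This gives (b).

(c) Set $d=\dim H$, and choose any generators as in \S\ref{sstwists}. Consider
the representations whose handles $2,\ldots,g$ fix a non-zero vector of
$[\fh,\fh]$. They form a set of dimension at most
\[
2d+d+(2g-2)(d-1).
\]
Since $g>d+1$, this is less than $(2g-1)d\le\dim W$. So at a general point of
$W$ there is no such vector. At such a point the map
$\prod_{i\ge2}[a_i,b_i]:H^{2g-2}\to[H,H]$ is a submersion~\cite{Goldman84}.
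Hence the image of $b_1$ can be perturbed arbitrarily inside $W$.

So there is a point $\rho_1\in W$, smooth on $\Hom(\pi,H)$, such that
$\rho_1(b_1)$ lies in a maximal torus. The twists of $\rho_1$ by this torus
form an irreducible family. It lies in $W$ and contains the image of $\rho_1$
under the Dehn twist along $b_1$. That image is again a smooth point, so the
Dehn twist preserves $W$. Dehn twists along simple curves generate
$\Mod(\Sigma)$, and the connected group $H$ preserves $W$. Thus $\cW=W$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{families}}\label{sproofs}

\subsection{Proof of Proposition~\ref{basic}}\label{sbasic}
The connection on $M\to S$ is algebraic~\cite[\S8]{Simpson}: vector fields on
$S$ lift to derivations of $\cO_M$ tangent to the leaves. These derivations
preserve the ideal of functions vanishing on a leaf. So the zero set of this
ideal is a union of leaves, which is (a).

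For (b), pull the family back along $X\to S$, so that it acquires a section.
By~\cite[\S9]{Simpson}, the $H$-connections framed along this section form a
scheme of finite type. Its analytification is the flat bundle with fiber
$\Hom(\pi,H)$. The transports of $W$ form an irreducible component of this
analytic space, and hence of the scheme. The image of this component in $M$ is
constructible, so its usual and Zariski closures coincide. The description of
the fiber follows from the local triviality of $M$ over $S$.

\subsection{Vanishing cycles}
\begin{lemma}\label{versal}
In a versal family every simple curve $\gamma$ is a vanishing cycle.
\end{lemma}

\begin{proof}
Take any smoothing $\cX\to T$ of an irreducible curve of arithmetic genus $g$
with one node. Choose an orientation preserving homeomorphism from $\Sigma$ to
a nearby fiber $\cX_{t_0}$ that takes $\gamma$ to the shrinking curve. It
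defines a point of the Teichm\"uller space, which is the universal cover of
$S$. So we get a path from $s_0$ to a point $s_1\in S$ with
$X_{s_1}\cong\cX_{t_0}$. The fiber product of $T\setminus0$ and $S$ over the
moduli stack is finite \'etale over $T\setminus0$. Its component through
$(t_0,s_1)$ gives the required degeneration.
\end{proof}

\subsection{The closure of a leaf}
We prove both theorems at once. Let $\cV$ be the set of vanishing cycles, and
let $W$ be as in Proposition~\ref{orbit}.

First, $W$ contains a $\cV$-mobile point. Indeed, $\cW$ contains one by
Proposition~\ref{exist}. For Theorem~\ref{families} we have $\cW=W$. For
Theorem~\ref{main} the set $\cV$ consists of all simple curves, so
$\Aut^+(\pi)\times H$ preserves mobility, and we can move the point to $W$.

By Lemma~\ref{mobile}(a), the points of $W$ that are not $\cV$-mobile lie in
countably many proper subvarieties. Over a very general point of $[W]$, each
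of them meets the fiber of $W\to[W]$ in a subset of smaller dimension. Hence a
very general point of $[W]$ is the class of a $\cV$-mobile point of $W$.

Let $Z$ be the Zariski closure of the leaf of $\rho$. By
Proposition~\ref{basic} it is invariant and lies in $M_W$. The fiber $Z_{s_0}$
is an algebraic set of connections. Therefore, as an analytic subset of $M_B$,
it has only \emph{finitely many} irreducible components.

This subset lies in the union of the $\Gamma$-translates of $[W]$. It contains
$\Gamma\cdot[\rho]$, so it is Zariski dense in that union by
Proposition~\ref{orbit}(b). Thus one of its components is Zariski dense in
$[W]$. By Baire's theorem this component is not contained in a countable union
of proper subvarieties of $[W]$. So it contains the class of a $\cV$-mobile
point of $W$.

This point lies in $Y=Z_B\cap\Hom(\pi,H)$. By Theorem~\ref{twist} the closed
analytic set $Y$ is $\gamma$-stable for all $\gamma\in\cV$.
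Lemma~\ref{mobile}(b) gives $Y\supset W$. Hence $Z=M_W$.

\subsection{Dimensions and the Corollary}
A very general point of $W$ has dense image in $H$, since this holds for
$\rho$. If two such representations are conjugate in $GL_r$, they are
conjugate by the normalizer of $H$. For reductive $H$, the product of $H$ and
its centralizer has finite index in the normalizer. So the general fiber of
$W\to[W]$ has dimension $\dim H-\dim Z(H)$. Since $\dim Z(H)=\dim\fh^H$,
formula~(\ref{dimension}) follows from~(\ref{Z1}). This completes the proofs of
Theorems~\ref{main} and~\ref{families}.

The reductive subgroups of $GL_r$ form countably many conjugacy classes, so
there are countably many varieties $M_W$. A Zariski closed invariant set is
the union of the closures of its leaves. Since $\C$ is uncountable, it is a
finite union of varieties $M_W$. This gives part (a) of the Corollary. In the
same way, Proposition~\ref{orbit}(b) shows that a Zariski closed
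$\Gamma$-invariant subset of $M_B$ is a finite union of fibers $(M_W)_{s_0}$.
This gives part (b).

\section{Proof of Theorem~\ref{ranktwo}}

The last assertion follows from the first by the countability argument just
given. Let $Z$ be the Zariski closure of the leaf of $\rho$. We have to show
that $Z_B\supset W$. By Theorem~\ref{twist} and Lemma~\ref{versal}, $Z_B$ is
$\gamma$-stable for every simple curve. There is nothing to prove if $H$ is
finite.

\subsection{The torus and its normalizer}
If $H$ is the diagonal torus, then $\rho$ is given by a character $\chi$ of
$H_1(\Sigma,\Z)$ of infinite order. Choose simple curves $\gamma_i$ that form a
basis of the rational homology, such that all $\chi(\gamma_i)$ have infinite
order. The twist along $\gamma_i$ multiplies $\chi$ by the character
$\delta\mapsto t_i^{\gamma_i\cdot\delta}$. For very general $t_i$ the values on
all the $\gamma_j$ keep infinite order, so we can perform these twists one
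after another. We obtain a dense subset of $W$.

If $H$ is the normalizer of the torus, choose the generators so that only
$\rho(b_1)$ is not diagonal. The relation gives $\rho(a_1)=\pm1$. Up to
conjugation, a point of $W$ is determined by a character of the handles
$2,\ldots,g$. For $\rho$ this character has infinite order, and the same
argument applies to these handles.

\subsection{Moving curves}
Now let $H=SL_2$. Let $V$ be an irreducible component of the analytic set
$Z_{s_0}$ through $[\rho]$. Call an element of $\pi$ \emph{moving} if its trace
is non-constant on $V$.

The traces of the ordered subproducts of
$a_1b_1^{-1}a_2b_2^{-1}\cdots a_gb_g^{-1}$ generate the ring of functions on
the character variety~\cite{Horowitz}. These subproducts are simple by
\S\ref{ssmoves}. If none of them were moving, $V$ would be a point. Since
$Z_{s_0}$ has finitely many components, $[\rho]$ would then have a finite
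orbit. For $g\ge2$ a semisimple $SL_2$-representation with a finite orbit has
finite image~\cite[Theorem~A]{BGMW}. So some simple curve is moving.

Call a pair \emph{dual} if it is obtained from a standard pair by simultaneous
conjugation, exchanging the entries, or inverting an entry. Let $(x,y)$ be
standard in one block, and let $s$ be simple in a disjoint block. Then
\begin{equation}\label{dualpair}
(sx,y)\mbox{ is dual.}
\end{equation}
If $s$ is on the right, this follows from~(\ref{product}). If $s$ is on the
left, note that $(a_2,b_1^{-1}a_2b_2)$ is dual by~(\ref{move3}), and substitute
$s$ for $b_1^{-1}$ and $(y^{-1},yx)$ for $(a_2,b_2)$.

Suppose that $(x,y)$ is dual, $x$ is moving, and $y$ is not. At a very general
point of $V$ the image of $x$ is generic, and the twists along $x$ stay in $V$.
So $\tr(yh)$ does not depend on the element $h$ of the torus containing $x$.
This means that $y$ is antidiagonal in an eigenbasis of $x$, that is,
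\begin{equation}\label{anti}
\tr(yx^n)=0\mbox{ on $V$ for all $n\in\Z$.}
\end{equation}

\begin{lemma}\label{allmove}
Every simple curve is moving.
\end{lemma}

\begin{proof}
Any two simple curves are joined by a chain in which neighbours meet exactly
once~\cite[Chapter~4]{FarbMargalit}. If the lemma fails, we can therefore
choose the generators so that $a=a_1$ is moving and $b=b_1$ is not.

Consider a representation whose character is the generic point of the Zariski
closure of $V$, over an algebraically closed field. We identify elements of
$\pi$ with their matrices. We may take $a$ diagonal. By~(\ref{anti}), $b$ is
antidiagonal, so $[a,b]=a^2$. Below, $\beta$ stands for either $b$ or $ba$.
These two elements are not moving and span the antidiagonal matrices, as do
their inverses. The pairs $(a,\beta)$ and $(\beta^{-1},\beta a\beta^{-1})$ are
standard.

Let $s$ be simple in the handles $2,\ldots,g$. We claim:
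\begin{equation}\label{claim}
\mbox{if $s$ is not diagonal, then $as$ is not moving and $\beta^{-1}s$ is
moving.}
\end{equation}
Indeed, $(sa,\beta)$ is dual by~(\ref{dualpair}). If $sa$ were
moving,~(\ref{anti}) would give $\tr(sa\beta)=0$ for both $\beta$, making $s$
diagonal. Likewise $(s\beta^{-1},\beta a\beta^{-1})$ is dual, and its second
entry is moving and diagonal. If $s\beta^{-1}$ were not moving, it would be
antidiagonal, again making $s$ diagonal.

The image of $\pi$ does not normalize a torus, since $\rho$ is Zariski dense.
So, changing the generators of the handles $2,\ldots,g$, we may assume that
$x=a_2$ is neither diagonal nor antidiagonal. Set $y=b_2$.

The pair $(\beta^{-1}x,y)$ is dual, and its first entry is moving. If $y$ is
not moving, then $\tr(\beta^{-1}xy)=0$ for both $\beta$, so $xy$ is diagonal.
Similarly, if $yx$ is not moving, then $xyx$ is diagonal. These matrices cannot
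both be diagonal. Replacing $y$ by $yx$ if necessary, we may assume that $y$ is
moving.

The pair $(ax,y)$ is dual, and $ax$ is not moving. So $ax$ is antidiagonal in
an eigenbasis of $y$, and
\begin{equation}\label{invert}
xyx^{-1}=a^{-1}y^{-1}a.
\end{equation}
Since $x$ is not antidiagonal, $y$ is not diagonal. Neither is $xyx^{-1}$,
by~(\ref{invert}).

Let $s$ be simple in the handles $3,\ldots,g$, if there are any.
By~(\ref{product}) the pairs $(xs,s^{-1}ys)$ and $(xys,s^{-1}ys)$ are standard
in the handles $2,\ldots,g$. Since $xyx^{-1}$ is not diagonal, one of $xs$ and
$xys$ is not diagonal; call it $x'$. Then $ax'$ is not moving
by~(\ref{claim}), while $(ax',s^{-1}ys)$ is dual. So~(\ref{anti}) gives
\[
\tr(axs)=\tr(axys)=0.
\]
In an eigenbasis of $y$, the matrices $ax$ and $axy$ span the antidiagonal
ones. Hence $s$ is diagonal in that basis.

Thus the generators of the handles $3,\ldots,g$ commute, and the relation of
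$\pi$ becomes $[a,b][x,y]=1$. By~(\ref{invert}) it reads $(ay^{-1})^2=1$. In
$SL_2$ this forces $y=\pm a$. But $y$ is not diagonal, a contradiction.
\end{proof}

\subsection{End of the proof}
Let $\sigma$ represent a very general point of $V$. It is irreducible, and by
Lemma~\ref{allmove} the element $\sigma(\gamma)$ is generic for every simple
curve $\gamma$.

Suppose that a cocycle $\xi$ is orthogonal to all the twist cocycles. The
derivative of $\tr\sigma(\gamma)$ in the direction of $\xi$ is
$\tr(\xi(\gamma)\sigma(\gamma))$, and it vanishes by~(\ref{duality}). These
traces generate the ring of functions on the character variety, whose tangent
space at $[\sigma]$ is $H^1(\pi,\mathfrak{sl}_2)$. So $\xi$ is a coboundary.

Thus $\sigma$ is mobile with respect to the set of all simple curves. The
variety $\Hom(\pi,SL_2)$ is irreducible~\cite{RBC}, so Lemma~\ref{mobile}(b)
shows that it is contained in $Z_B$. This proves Theorem~\ref{ranktwo}.

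\end{document}
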